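# The classification of Lorentzian and of irreducible conformal holonomy algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all subalgebras of $\mathfrak{so}(2,n)$, $n\ge3$, that occur as the holonomy algebra of the normal tractor connection of a Lorentzian conformal manifold. We also determine all irreducible conformal holonomy algebras, in every dimension and signature. Both theorems hold for smooth conformal structures, and every algebra on the lists is realised. There are exactly three Lorentzian conformal holonomy algebras in dimension three and eleven in dimension four. From dimension six on there are continuous families.

## 1. Introduction

A connected conformal manifold of dimension $n\ge 3$ carries the normal tractor connection [BEG]. Its holonomy algebra $\mathfrak h\subset\mathfrak{so}(V)$ is the *conformal holonomy algebra*. The fibre $V$ is an indefinite inner product space of dimension $n+2$, of signature $(2,n)$ in the Lorentzian case. The basic problem is to decide which subalgebras occur.

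### Previous results

* The Riemannian case was settled by Armstrong [Arm]; see also [AL]. In any signature, invariant nondegenerate subspaces correspond to products of Einstein metrics on a dense open set [Lei].
* In Lorentzian signature the irreducible possibilities are $\mathfrak{so}(2,n)$ and $\mathfrak{su}(1,n/2)$ [DL, ADL].
* An invariant totally null plane corresponds to a pure radiation metric with parallel rays on a dense open set. This is due to Leistner [L1] and, in any signature, to Leistner and Nurowski [LN]; see also [Lis]. These results do not say which algebras occur.
* Galaev [G2] classified the holonomy of Ricci-flat Lorentzian metrics. Combined with work of Alekseevsky, Cortés and Leistner [ACL], this determines their indecomposable conformal holonomy when there is no parallel null vector. Irreducible holonomy of metric cones is also studied in [ACL].
* In general signature, Alt [Alt] treated groups acting transitively on the Möbius sphere. Čap, Gover, Graham and Hammerl [CGGH] related conformal and ambient holonomy, and concluded that Berger's list applies to real-analytic structures of odd dimension. Alt, Di Scala and Leistner [ADL] asked for a conformal Berger criterion. They also asked whether the isotropy algebra of an irreducible symmetric space, other than $\mathfrak{so}(V)$, can occur.

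### New results

Let $\mathcal C$ be the following list of irreducible orthogonal representations, with the metric taken up to sign:

$$
\begin{gathered}
\mathfrak{so}(r,s)\ \ (r+s\ge5),\qquad \mathfrak{su}(r,s)\subset\mathfrak{so}(2r,2s)\ \ (r+s\ge3),\qquad \mathfrak{sp}(r,s)\subset\mathfrak{so}(4r,4s)\ \ (r+s\ge2),\\
\mathfrak g_2\subset\mathfrak{so}(7),\qquad \mathfrak g_{2(2)}\subset\mathfrak{so}(3,4),\qquad \mathfrak{spin}(7)\subset\mathfrak{so}(8),\qquad \mathfrak{spin}(3,4)\subset\mathfrak{so}(4,4),\\
\mathfrak{so}(m,\mathbb C)\subset\mathfrak{so}(m,m)\ \ (m\ge5),\qquad \mathfrak g_2^{\mathbb C}\subset\mathfrak{so}(7,7),\qquad \mathfrak{spin}(7,\mathbb C)\subset\mathfrak{so}(8,8).
\end{gathered}
$$

Let $\mathcal R$ consist of $\mathcal C$ together with $\mathfrak{so}(r,s)$ for $r+s=4$, $\mathfrak{su}(2)\subset\mathfrak{so}(4)$, and $\mathfrak{so}(4,\mathbb C)$.

**Theorem A.** *Let $V$ be indefinite of dimension $n+2\ge5$. An irreducible subalgebra of $\mathfrak{so}(V)$ is a conformal holonomy algebra if and only if it belongs to $\mathcal C$.*

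The Lorentzian theorem needs some notation. Identify $\Lambda^2V$ with $\mathfrak{so}(V)$ by $(a\wedge b)c=\langle b,c\rangle a-\langle a,c\rangle b$. Write $\mathbb R^{2,n}=L\oplus E\oplus L'$, where $L,L'$ are totally null planes and $E=(L\oplus L')^\perp$ is Euclidean. Let $p,q$ be a basis of $L$ and put $z=p\wedge q$. The stabiliser of $L$ is
$$
(\mathfrak{gl}(L)\oplus\mathfrak{so}(E))\ltimes(L\wedge E\oplus\mathbb Rz),\qquad [a\wedge e,\,b\wedge e']=-\langle e,e'\rangle\,a\wedge b .
$$
Let $\mathfrak a_p\subset\mathfrak{gl}(L)$ be the two-dimensional annihilator of $p$.

For a subspace $T\subset L\wedge E$ and $0\ne K\in L$ put
$$
D_K(T)=\{e\in E: K\wedge e\in T\},\qquad d(T)=\min_K\dim D_K(T).
$$
Call $T$ *ruled* if it is spanned by the values of finitely many curves $t\mapsto(q+tp)\wedge e_j(t)$, with $e_j:\mathbb R\to E$ polynomial.

**Theorem B.** *A subalgebra $\mathfrak h\subset\mathfrak{so}(2,n)$, $n\geq 3$, is the conformal holonomy algebra of a smooth Lorentzian $n$-manifold if and only if it is conjugate to one of the following. All decompositions of $V$, $U$ and $E$ are orthogonal.*

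**(I)** *$\mathfrak h=\mathfrak h_1\oplus\dots\oplus\mathfrak h_k$, where $k\ge0$, $V=V_0\oplus V_1\oplus\dots\oplus V_k$, and each $\mathfrak h_i\subset\mathfrak{so}(V_i)$ belongs to $\mathcal C$.*

**(II)** *$\mathfrak h=(\mathfrak h_1\oplus\dots\oplus\mathfrak h_k)\ltimes p\wedge(U_1\oplus\dots\oplus U_j)$ with $j\le k$. Here $U=U_0\oplus U_1\oplus\dots\oplus U_k$ is a complement of $\mathbb Rp$ in $p^\perp$, each $\mathfrak h_i\subset\mathfrak{so}(U_i)$ belongs to $\mathcal R$, and $\mathfrak h_i\in\mathcal C$ for $i>j$.*

**(III)** *$\mathfrak h=(\mathfrak a\oplus\mathfrak k)\ltimes(T\oplus[T,T])$, where*

* *$\mathfrak a$ is one of $0$, $\mathfrak{sl}(L)$, $\mathfrak a_p$, $\mathfrak{gl}(L)$;*
* *$E=E_0\oplus E_1\oplus\dots\oplus E_k$ and $\mathfrak k=\mathfrak k_1\oplus\dots\oplus\mathfrak k_k$, with each $\mathfrak k_i\subset\mathfrak{so}(E_i)$ a nonzero irreducible Riemannian holonomy algebra;*
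* *$T=T_0\oplus\dots\oplus T_k$, with each $T_i\subset L\wedge E_i$ invariant under $\mathfrak a\oplus\mathfrak k$, and $T_0$ is ruled.*

*These data are subject to four conditions:*

1. *For $i\ge1$, if $T_i\ne L\wedge E_i$ then $\mathfrak k_i\in\mathcal R$, and if $T_i=0$ then $\mathfrak k_i\in\mathcal C$.*
2. *If $\mathfrak a\subset\mathfrak{sl}(L)$, then every $\mathfrak k_i$ belongs to $\mathcal R$ or is $\mathfrak{so}(3)$ acting on $\mathbb R^3$.*
3. *If $\mathfrak a\not\subset\mathfrak{sl}(L)$, then for some $i\ge1$ we have $T_i=L\wedge E_i$ and $\mathfrak k_i$ is none of the Ricci-flat holonomy representations $\mathfrak{su}(m)$, $\mathfrak{sp}(m)$, $\mathfrak g_2$, $\mathfrak{spin}(7)$.*
4. *If $\mathfrak a=0$ then $d(T)\ne1$. If $\mathfrak a=\mathfrak{sl}(L)$ then $T\ne0$.*

The three types are not disjoint; for example, each contains $0$. Type (III) is the pure radiation case of [L1, LN], and it takes most of the work.

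Write $\mathfrak{heis}_{2m+1}=L\wedge\mathbb R^m\oplus\mathbb Rz$.

**Corollary C.** *Up to conjugacy, the Lorentzian conformal holonomy algebras for $n=3$ are $0$, $\mathfrak{sl}(L)\ltimes\mathfrak{heis}_3$ and $\mathfrak{so}(2,3)$. For $n=4$ they are*
$$
\begin{gathered}
0,\quad\mathfrak{so}(1,4),\quad\mathfrak{so}(2,3),\quad\mathfrak{so}(2,4),\quad\mathfrak{su}(1,2),\quad\mathfrak{so}(1,3)\ltimes\mathbb R^{1,3},\quad\mathfrak{heis}_5,\\
\mathfrak{sl}(L)\ltimes\mathfrak{heis}_3,\quad\mathfrak{sl}(L)\ltimes\mathfrak{heis}_5,\quad(\mathfrak a_p\oplus\mathfrak{so}(2))\ltimes\mathfrak{heis}_5,\quad(\mathfrak{gl}(L)\oplus\mathfrak{so}(2))\ltimes\mathfrak{heis}_5 .
\end{gathered}
$$
*For every $n\ge6$ there are uncountably many conjugacy classes.*

**Corollary D.** *An irreducibly acting isotropy algebra of a pseudo-Riemannian symmetric space, other than $\mathfrak{so}(V)$, is a conformal holonomy algebra if and only if it is $\mathfrak{so}(m,\mathbb C)$ with $m\ge5$.*

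This answers the question of [ADL].

The main tool is Proposition 3, a Berger criterion that can be tested on an arbitrarily small open subset of the null quadric. It makes the problem algebraic and removes any need to analyse singular sets. We do not treat disconnected holonomy groups or reducible holonomy in higher signature.

## 2. Preliminaries

### Tractors

A metric $g$ with Schouten tensor $\rho$ splits the tractor bundle as $\mathcal T=\mathbb RX\oplus TM\oplus\mathbb RJ$. Here $X,J$ are null, orthogonal to $TM$, and $\langle X,J\rangle=1$. The connection is
$$
\nabla_YX=Y,\qquad\nabla_YZ=\nabla^g_YZ-\rho(Y,Z)X-g(Y,Z)J,\qquad\nabla_YJ=\rho(Y,\cdot)^\sharp. \tag{1}
$$
Its curvature $\Omega$ annihilates $X$, and its components are the Weyl and Cotton tensors.

We use the following **recognition theorem** [CG1, §2.2]. Suppose a bundle of rank $n+2$ over an $n$-manifold has a metric, a metric connection, and a null section $X$ such that $\nabla X:TM\to X^\perp/\mathbb RX$ is an isomorphism. Suppose the curvature annihilates $X$ and the induced $\operatorname{End}(TM)$-valued two-form has zero Ricci contraction. Then the connection is the normal tractor connection of the metric $\langle\nabla X,\nabla X\rangle$.

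We also use that the holonomy algebra of a real-analytic connection does not change on restriction to a connected open set.

### Algebraic curvature

Let $U$ be an inner product space and $\mathfrak k\subset\mathfrak{so}(U)$ a subalgebra. A set of $\mathfrak k$-valued maps *spans* $\mathfrak k$ if their values do.

Let $\mathcal K(\mathfrak k)$ be the space of Ricci-flat algebraic curvature tensors $\Lambda^2U\to\mathfrak k$. It is zero if $\dim U\le3$. If $\mathfrak k$ preserves an orthogonal splitting $U_1\oplus U_2$, the Bianchi identity gives
$$
\mathcal K(\mathfrak k)=\mathcal K(\mathfrak k\cap\mathfrak{so}(U_1))\oplus\mathcal K(\mathfrak k\cap\mathfrak{so}(U_2)). \tag{2}
$$

Let $\mathcal P(\mathfrak k)$ be the space of linear maps $P:U\to\mathfrak k$ for which the cyclic sum of $\langle P(a)b,c\rangle$ vanishes. Put $\nu(P)=\sum_j\epsilon_jP(e_j)e_j$, where $(e_j)$ is an orthonormal basis with signs $\epsilon_j$. Let $\mathcal P_0(\mathfrak k)=\ker\nu$. If $R\in\mathcal K(\mathfrak k)$, then $R(a,\cdot)\in\mathcal P_0(\mathfrak k)$.

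**Theorem LG** (Leistner [L2]; Galaev [G1], see also [G2, §3]). *Let $E$ be Euclidean. Then $\mathfrak k\subset\mathfrak{so}(E)$ is spanned by $\mathcal P(\mathfrak k)$ if and only if it is a Riemannian holonomy algebra. In that case $\mathcal P(\mathfrak k)=\bigoplus\mathcal P(\mathfrak k_i)$, summed over the nonzero irreducible de Rham factors. Moreover:*

* *$\mathfrak k_i$ is spanned by $\mathcal P_0(\mathfrak k_i)$ if and only if $\mathfrak k_i\in\mathcal R$ or $\mathfrak k_i=\mathfrak{so}(3)$ on $\mathbb R^3$;*
* *$\mathcal P(\mathfrak k_i)=\mathcal P_0(\mathfrak k_i)$ if and only if $\mathfrak k_i$ is $\mathfrak{su}(m)$, $\mathfrak{sp}(m)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$.*

**Lemma 1.** *If $P\in\mathcal P(\mathfrak k)$ and $C\in\mathfrak{so}(U)$ commutes with $\mathfrak k$, then $\operatorname{tr}(CP(e))=2\langle C\nu(P),e\rangle$.*

*Proof.* Apply the cyclic identity to $(e,Ce_j,e_j)$, multiply by $\epsilon_j$, and sum over $j$. The first term gives $\operatorname{tr}(CP(e))$. Each of the other two gives $-\langle C\nu(P),e\rangle$. ∎

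The next lemma is the Ricci-flat part of Berger's list, in the algebraic form that we need.

**Lemma 2.** *Let $0\ne\mathfrak k\subset\mathfrak{so}(U)$ be irreducible and spanned by $\mathcal K(\mathfrak k)$. Then $\mathfrak k\in\mathcal R$. If it is spanned by elements of $\mathcal K(\mathfrak k)$ that each have a non-null vector in their kernel, then $\mathfrak k\in\mathcal C$.*

*Proof.* The algebra $\mathfrak k$ is reductive. By Schur's lemma, a nonzero central element $C$ is a multiple of a complex structure, so $\operatorname{tr}C^2\neq0$. But Lemma 1 shows that $C$ is trace-orthogonal to $\mathfrak k$. Hence $\mathfrak k$ is semisimple.

A compact real form of $\mathfrak k_{\mathbb C}$ preserves a Euclidean real form of $U_{\mathbb C}$. It is again spanned by its Ricci-flat curvature tensors, because $\mathcal K$ commutes with complexification. By (2) and Theorem LG, it is a sum of definite members of $\mathcal R$ acting on separate blocks.

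Complex conjugation with respect to $U$ permutes the complexified blocks. As $U$ is irreducible, there is no trivial summand, and there is either one block or two conjugate blocks.

Two conjugate blocks must each be irreducible over $\mathbb C$. This gives $\mathfrak{so}(m,\mathbb C)$ with $m\ge4$, $\mathfrak g_2^{\mathbb C}$, or $\mathfrak{spin}(7,\mathbb C)$.

With one block, $\mathfrak k$ is a real form of a complexified definite member of $\mathcal R$. The forms $\mathfrak{sl}(m,\mathbb R)$ and $\mathfrak{sp}(m,\mathbb R)$ act reducibly. For $\mathfrak{sl}(m,\mathbb H)$ with $m\ge2$, $\mathfrak{spin}(1,6)$ and $\mathfrak{spin}(2,5)$, the representation has no real form. The remaining forms are in $\mathcal R$.

Finally, a Ricci-flat curvature tensor in dimension four with a non-null vector in its kernel is zero. This holds over $\mathbb R$ and over $\mathbb C$, and it excludes $\mathcal R\setminus\mathcal C$. ∎

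## 3. A conformal Berger criterion

Let $\mathcal Q$ be the quadric of null lines in $V$. It is a connected real-analytic manifold. For $[X]\in\mathcal Q$ and a linear subspace $\mathfrak h\subset\mathfrak{so}(V)$, let $\mathcal N_X(\mathfrak h)$ be the space of maps $\kappa:\Lambda^2X^\perp\to\mathfrak h$ satisfying
$$
\kappa(X,\cdot)=0,\qquad\kappa(a,b)X=0,\qquad\sum_{\rm cyclic}\kappa(a,b)c=0,\qquad\sum_j\epsilon_j\kappa(a,e_j)e_j=0 .
$$
Here $a,b,c\in X^\perp$, and the $e_j$ project to an orthonormal basis of $X^\perp/\mathbb RX$. The tractor curvature satisfies these identities, because the Weyl and Cotton tensors are trace-free and have vanishing cyclic sums.

From here to the end of Section 5, $\mathfrak h$ is a conformal holonomy algebra.

**Proposition 3.** *For every nonempty open set $O\subset\mathcal Q$, the algebra $\mathfrak h$ is spanned by $\bigcup_{[X]\in O}\mathcal N_X(\mathfrak h)$. If $n\ne4$, it is also spanned by $\mathcal K(\mathfrak h)$.*

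*Proof.* Let $\mathcal H$ be the holonomy bundle, whose points are the parallel transports $\tau:V\to\mathcal T_y$. Define $\delta:\mathcal H\to\mathcal Q$ by $\delta(\tau)=[\tau^{-1}X]$. Since $\nabla_YX=Y$, the map $\delta$ is a submersion. The transported curvature $\kappa_\tau$ lies in $\mathcal N_{\delta(\tau)}(\mathfrak h)$. By the Ambrose–Singer theorem, the $\kappa_\tau$ span $\mathfrak h$.

Let $\mathfrak h'\subset\mathfrak h$ be the subspace spanned by the $\mathcal N_X(\mathfrak h)$ with $[X]\in O$. The spaces $\mathcal N_X(\mathfrak h')\subset\mathcal N_X(\mathfrak h)$ are locally kernels of matrices depending analytically on $X$. So each has its minimal dimension on a dense open subset of $\mathcal Q$. They agree over $O$, hence over a dense open set. The preimage of this set under the open map $\delta$ is dense in $\mathcal H$. By continuity every $\kappa_\tau$ takes values in $\mathfrak h'$, so $\mathfrak h'=\mathfrak h$.

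For $n\ne4$, the curvature of the Fefferman–Graham ambient metric defines a Ricci-flat algebraic curvature tensor on each tractor fibre. By [GP] (see [CGGH, §3]) it equals
$$
Z_A{}^aZ_B{}^b\,\Omega_{ab}-\tfrac{2}{n-4}X_{[A}Z_{B]}{}^b\,\nabla^c\Omega_{cb},
$$
where $Z$ is the projection of $\mathcal T$ to $TM$. Its values lie in the holonomy algebra and include all values of $\Omega$. Now apply Ambrose–Singer again. ∎

**Lemma 4.**

(a) *If $\mathfrak hy\subset\mathbb Ry'$ for some $y,y'\in V$, then $\mathfrak hy=0$.*

(b) *Suppose the values of $\kappa\in\mathcal N_X(\mathfrak h)$ annihilate a vector $Y$ with $\langle X,Y\rangle\ne0$. Then $\kappa$ extends to an element of $\mathcal K(\mathfrak h)$ with the same values and with $X,Y$ in its kernel.*

(c) *Suppose $\mathfrak h$ preserves a nontrivial orthogonal splitting $V_1\oplus V_2$. Then $\mathfrak h=\mathfrak h_1\oplus\mathfrak h_2$ with $\mathfrak h_i\subset\mathfrak{so}(V_i)$. If $\dim V_1\le4$ then $\mathfrak h_1=0$. If $\mathfrak h_1$ is nonzero and irreducible, then $\mathfrak h_1\in\mathcal C$.*

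*Proof.* (a) Assume $y'\neq0$ and take $O=\{\langle X,y'\rangle\ne0\}$. Any value $A$ of an element of $\mathcal N_X(\mathfrak h)$ satisfies $\langle Ay,X\rangle=0$. For $[X]\in O$ this forces $Ay=0$. Apply Proposition 3.

(b) The space $\Pi=\{X,Y\}^\perp$ is a nondegenerate complement of $\mathbb RX$ in $X^\perp$. The restriction of $\kappa$ is a Ricci-flat curvature tensor on $\Pi$. Extend it by zero.

(c) Write $X=X_1+X_2$. A quadratic form vanishing on the null cone is a multiple of the metric, so $O=\{\langle X_1,X_1\rangle\ne0\}$ is nonempty. Apply (b) with $Y=X_1$, and then (2). It follows that $\mathfrak h$ splits, and that $\mathfrak h_1$ is spanned by elements of $\mathcal K(\mathfrak h_1)$ with a non-null vector in their kernel. These vanish if $\dim V_1\le 4$. Lemma 2 gives the last claim. ∎

## 4. Necessity in Theorem A and in types (I) and (II)

**Theorem A.** Let $\mathfrak h$ be irreducible. Suppose first that it commutes with a symmetric complex structure $I$. Then $\langle X,IX\rangle\ne0$ on a nonempty open subset of $\mathcal Q$. Lemma 4(b) with $Y=IX$, followed by Lemma 2, gives $\mathfrak h\in\mathcal C$.

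Suppose there is no such $I$. If $n\ne4$, then $\mathfrak h\in\mathcal R$ by Proposition 3 and Lemma 2. Since $\dim V\ge5$ and $\mathfrak h\ne\mathfrak{so}(4,\mathbb C)$, we get $\mathfrak h\in\mathcal C$.

Let $n=4$. No proper subalgebra of $\mathfrak{so}(6,\mathbb C)$ is irreducible on $\mathbb C^6$. So either $\mathfrak h=\mathfrak{so}(V)$, or its commutant is $\mathbb C$. In the second case the complex structure is skew, so $V$ has signature $(2,4)$ up to sign. Then $\mathfrak h=\mathfrak{su}(1,2)$ by the Lorentzian result [DL] quoted in the introduction.

**Theorem B without an invariant null plane.** Let $V=\mathbb R^{2,n}$. If $\mathfrak h$ preserves no nonzero totally null subspace, then every invariant subspace is nondegenerate. Theorem A and Lemma 4(c) show that $\mathfrak h$ is of type (I).

Suppose $\mathfrak h$ preserves a null line $\mathbb Rp$ but no totally null plane. By Lemma 4(a), $\mathfrak h\subset\mathfrak{so}(U)\ltimes p\wedge U$. Let $\mathfrak g$ be its projection to $\mathfrak{so}(U)$. By Lemma 4(b) with $Y=p$, the algebra $\mathfrak g$ is spanned by $\mathcal K(\mathfrak g)$.

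The space $U$ is Lorentzian and has no $\mathfrak g$-invariant null line, so all its invariant subspaces are nondegenerate. By (2) and Lemma 2, $U=U_0\oplus\dots\oplus U_k$ and $\mathfrak g=\mathfrak h_1\oplus\dots\oplus\mathfrak h_k$ with $\mathfrak h_i\in\mathcal R$.

As $\mathfrak g$ is semisimple, Whitehead's lemma gives, after conjugation, $\mathfrak h=\mathfrak g\ltimes p\wedge U'$ for a submodule $U'$. Lemma 4(a) gives $\mathfrak hU_0=0$, so $U'$ is a sum of some of the $U_i$ with $i\ge1$. Each remaining $U_i$ is $\mathfrak h$-invariant, so $\mathfrak h_i\in\mathcal C$ by Lemma 4(c). This is type (II).

## 5. Necessity in type (III)

Assume that $\mathfrak h$ preserves the totally null plane $L$. We attach three invariants to it:

* its image $\mathfrak a$ in $\mathfrak{gl}(L)$;
* its image $\mathfrak k$ in $\mathfrak{so}(E)$, where $E\cong L^\perp/L$;
* the image $T\subset L\wedge E\cong\operatorname{Hom}(L^\perp/L,L)$ of the ideal of $\mathfrak h$ acting trivially on both $L$ and $L^\perp/L$.

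We show that they satisfy the conditions of (III), and that $\mathfrak h$ is conjugate to $(\mathfrak a\oplus\mathfrak k)\ltimes(T\oplus[T,T])$.

We use the following elementary remark about any $T\subset L\wedge E$. Solving $(q+tp)\wedge e\in T$ over the field $\mathbb R(t)$ gives $d(T)$ polynomial curves $e_j(t)$. They form a basis of $D_{q+tp}(T)$ for all but finitely many $t$. Hence $T$ is ruled if it is spanned by its elements $K\wedge e$ with $K$ outside the finitely many exceptional lines.

### The curvature

Let $X\notin L^\perp$ be null. Choose $K$ spanning $L\cap X^\perp$, and $J\in L$ with $\langle J,X\rangle=1$. In the Lorentzian space $\Pi=\{X,J\}^\perp$ choose a null vector $N$ with $\langle K,N\rangle=1$. Identify $E_X=\{X,J,K,N\}^\perp$ with $E$ through $L^\perp/L$.

**Lemma 5.** *Every $\kappa\in\mathcal N_X(\mathfrak h)$ has the form*
$$
\begin{aligned}
\kappa(e,e')&=R(e,e')+K\wedge P^*(e,e'),&\qquad\kappa(K,e)&=0,\\
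\kappa(e,N)&=P(e)+K\wedge\bigl(Se+\langle\nu,e\rangle N+\langle w,e\rangle X\bigr),&\kappa(K,N)&=K\wedge\nu,
\end{aligned} \tag{3}
$$
*for $e,e'\in E_X$. Here $R\in\mathcal K(\mathfrak k)$, $P\in\mathcal P(\mathfrak k)$, $\nu=\nu(P)$ and $w\in E_X$. The endomorphism $S$ is symmetric and trace-free, and $\langle P^*(e,e'),e''\rangle=\langle P(e'')e,e'\rangle$.*

*Proof.* An endomorphism in $\mathfrak{so}(V)$ that preserves $L$ and annihilates $X$ lies in $\mathfrak{so}(E_X)\oplus K\wedge(E_X\oplus\mathbb RN\oplus\mathbb RX)$. So on $\Pi$ we have $\kappa=W+\gamma\otimes K\wedge X$, where $W$ is a Ricci-flat curvature tensor on $\Pi$ preserving $\mathbb RK$.

The defining identities give $\gamma\wedge K^\flat=0$ and $\gamma(K,\cdot)=0$. So the only components of $\gamma$ are $\gamma(e,N)=\langle w,e\rangle$.

The analysis of $W$ is as in [G2, §§3–4]. Write $W(a,b)K=\mu(a,b)K$. Pair symmetry gives $W(K,e)=0$, and the Bianchi identity then gives $\mu(e,e')=0$. Let $R(e,e')$ and $P(e)$ be the $\mathfrak{so}(E_X)$-parts of $W(e,e')$ and $W(e,N)$. Both satisfy their cyclic identities. Pair symmetry gives the term $P^*$ and the symmetry of $S$, and it determines $W(K,N)$ from $\mu$. Finally, Ricci-flatness says
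$$
\mu(K,N)=0,\qquad\operatorname{Ric}R=0,\qquad\mu(e,N)=\langle\nu(P),e\rangle,\qquad\operatorname{tr}S=0.\qquad∎
$$

By Proposition 3, the tensors (3) span $\mathfrak h$. This remains true if we exclude any finite set of lines $\mathbb RK$. We use this repeatedly.

### Step 1. The algebra $\mathfrak a$

On $L$, each value of (3) has image in $\mathbb RK$, and $\kappa(e,N)$ has trace $\langle\nu,e\rangle$.

Suppose $\mathfrak a\ne0$. If $\mathfrak a$ is irreducible, it contains $\mathfrak{sl}(L)$, because it has an element of rank one. Otherwise it preserves a line, which we may take to be $\mathbb Rp$. Then $\mathfrak a\subset\mathfrak a_p$ by Lemma 4(a). Equality holds because $\mathfrak a$ has rank-one elements with different images.

### Step 2. The image of $\mathfrak h$ in $\mathfrak{gl}(L)\oplus\mathfrak{so}(E)$ is $\mathfrak a\oplus\mathfrak k$

By (3), $\mathfrak k$ is spanned by $\mathcal P(\mathfrak k)$. So it is a Riemannian holonomy algebra. Let $E=E_0\oplus\dots\oplus E_k$ be its de Rham decomposition, with $E_0$ the trivial summand.

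If the image is smaller than $\mathfrak a\oplus\mathfrak k$, then by Goursat's lemma it is a fibre product over a nonzero common quotient. Since $\mathfrak k$ is compact, Step 1 shows that this quotient is $\mathbb R$, given on $\mathfrak a$ by the trace. So there is a central $C\in\mathfrak k$ such that, for all $A\in\mathfrak h$,
$$
\operatorname{tr}(A|_L)=\operatorname{tr}(C\,A|_{L^\perp/L}).
$$
Take $A=\kappa(e,N)$. Lemma 1 gives $\nu=2C\nu$, so $\nu=0$ because $C$ is skew. Then the trace vanishes on $\mathfrak a$, a contradiction.

The space $T$ is an $(\mathfrak a\oplus\mathfrak k)$-module. Decomposing it under $\mathfrak k$ gives $T=\bigoplus T_i$ with $T_i\subset L\wedge E_i$.

### Step 3. Restrictions on the $\mathfrak k_i$

For $i\ge1$ the space $D_K(T_i)$ is $0$ or $E_i$. If it is nonzero for two different lines $\mathbb RK$, then $T_i=L\wedge E_i$. By (3), the $E_i$-component $\nu_i$ of $\nu$ lies in $D_K(T_i)$.

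If $\mathfrak a\subset\mathfrak{sl}(L)$, then $\nu=0$ for all $\kappa$, and Theorem LG gives condition 2.

If $\mathfrak a\not\subset\mathfrak{sl}(L)$, then $\nu\ne0$ occurs for infinitely many lines $\mathbb RK$. So some $\nu_i$ is nonzero for two of them. This gives condition 3.

Suppose $T_i\ne L\wedge E_i$. After excluding one line we have $D_K(T_i)=0$, so $\nu_i=0$. Thus $\mathfrak k_i\in\mathcal R$, or $\mathfrak k_i=\mathfrak{so}(3)$ on $\mathbb R^3$. In the second case $R$ vanishes on $E_i$. Then (3) gives $P^*(E_i,E_i)\subset D_K(T_i)=0$, so $P$ vanishes on $E_i$ as well. This would force $\mathfrak k_i=0$. Hence $\mathfrak k_i\in\mathcal R$.

### Step 4. Splitting modulo $z$

We claim that, after conjugation by an element of $\exp(L\wedge E)$,
$$
\mathfrak h+\mathbb Rz=(\mathfrak a\oplus\mathfrak k)\ltimes(T\oplus\mathbb Rz). \tag{4}
$$
Modulo $T\oplus\mathbb Rz$, the algebra $\mathfrak h$ is the graph of a cocycle
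$$
c=\sum c_i:\ \mathfrak a\oplus\mathfrak k\longrightarrow\bigoplus_i(L\wedge E_i)/T_i .
$$
Conjugation changes $c$ by an arbitrary coboundary.

First cohomology vanishes when a reductive ideal acts completely reducibly and without invariants. Applied to $\mathfrak k$, this removes $c_i$ for $i\ge1$. Applied to $\mathfrak{sl}(L)$, it removes $c_0$ when $\mathfrak a\supset\mathfrak{sl}(L)$. If $\mathfrak a=0$, then $\mathfrak k$ is semisimple by condition 2, and Whitehead's lemma removes $c_0$.

Let $\mathfrak a=\mathfrak a_p$. It has a basis $B,B'$ with $Bq=q$ and $B'q=p$, so $[B,B']=-B'$. Invariance gives $T_0=p\wedge F'\oplus q\wedge F$ with $F\subset F'\subset E_0$. The only possible eigenvalues of $B$ on $(L\wedge E_0)/T_0$ are $0$ and $1$.

Subtract a coboundary so that $Bc_0(B)=0$. The cocycle identity then gives $Bc_0(\mathfrak k)=0$ and $(B+1)c_0(B')=0$. So $c_0$ takes values in $p\wedge E_0$ modulo $T_0$. Therefore $\mathfrak h$ maps $E_0\cap F^\perp$ into $\mathbb Rp$. By Lemma 4(a) it annihilates this space. Hence $F'=F$ and $c_0=0$, which proves (4).

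### Step 5. Consequences of the splitting

If $T_i=0$ with $i\ge1$, then $E_i$ is $\mathfrak h$-invariant by (4). Lemma 4(c) gives $\mathfrak k_i\in\mathcal C$. This completes condition 1.

If $T=0$, then the four-dimensional space $L\oplus L'$ is invariant, so $\mathfrak a=0$ by Lemma 4(c). In particular $\mathfrak a=\mathfrak{sl}(L)$ implies $T=L\wedge F$ for some $F\ne0$. Together with condition 3, this shows that
$$
\mathfrak a\ne0\ \Longrightarrow\ d(T)>0. \tag{5}
$$

By (4) we have $\mathfrak hE_0\subset L$. A value of $\kappa\in\mathcal N_X(\mathfrak h)$ therefore maps $E_0$ into $L\cap X^\perp=\mathbb RK$. So its $T_0$-component has the form $K\wedge e$. These components span $T_0$, even when finitely many lines are excluded. Thus $T_0$ is ruled.

### Step 6. The element $z$ and the condition $d(T)\neq1$

*Claim: if $\mathfrak a=0$ and $d(T)\le1$, then $\mathfrak h=[\mathfrak h,\mathfrak h]$.*

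Take $X$ such that $D=D_K(T)$ has dimension at most one. Then $D\subset E_0$. Let $\kappa\in\mathcal N_X(\mathfrak h)$. Since $\mathfrak a=0$, we have $\nu=w=0$. So the values of $\kappa$ generate a subalgebra $\mathfrak g\subset\mathfrak{so}(E_X)\ltimes K\wedge E_X$ with $\mathfrak g\cap(K\wedge E_X)\subset K\wedge D$.

The projection $\mathfrak s$ of $\mathfrak g$ to $\mathfrak{so}(E_X)$ is generated by values of elements of $\mathcal P_0(\mathfrak s)$. By Lemma 1 these are orthogonal to the centre of $\mathfrak s$, so $\mathfrak s$ is semisimple. By the theorems of Levi and Whitehead, we can change $N$ so that
$$
\mathfrak s\subset\mathfrak g\subset\mathfrak s\ltimes K\wedge D .
$$
In this frame, $S$ and $P^*$ take values in $D$. A trace-free symmetric endomorphism of rank at most one is zero, so $S=0$. The values of $P^*$ are orthogonal to $E_0$, so $P^*=0$. Thus $\kappa$ takes values in $\mathfrak s\subset[\mathfrak h,\mathfrak h]$. Proposition 3 now proves the claim.

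If $\mathfrak a=0$ and $d(T)=1$, then $T_0\neq0$. By (4), $T_0$ is an abelian quotient of $\mathfrak h$, which contradicts the claim. This completes condition 4.

If $d(T)=0$, then $\mathfrak a=0$ by (5), and $T_0=0$ because it is ruled. The claim and (4) give $\mathfrak h=[\mathfrak h,\mathfrak h]=\mathfrak k\ltimes(T\oplus[T,T])$.

If $d(T)>0$, then $T$ contains a nonzero curve $(q+tp)\wedge e(t)$. Its bracket with its own derivative is $|e(t)|^2z$. So $\mathbb Rz=[T,T]\subset\mathfrak h$, and (4) is the required description.

This proves necessity in Theorem B. It also shows that **the invariants $(\mathfrak a,\mathfrak k,T)$ determine $\mathfrak h$ up to conjugacy**.

## 6. Existence in Theorem A and in types (I) and (II)

### 6.1. Building blocks

An *Euler field* is a vector field $\xi$ with $\nabla\xi=\mathrm{id}$, such as $r\partial_r$ on a metric cone. It lies in the kernel of the curvature.

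**Cones.** Every definite member of $\mathcal C$ is the holonomy algebra of an analytic Ricci-flat Riemannian cone [Bär, Arm]. We need two indefinite families as well.

For $\mathfrak{so}(r,s)$ with $r+s\ge5$, take the Ricci-flat cone over an Einstein product of two pseudo-spheres of dimensions at least two. By choosing their signatures and the overall sign, we can give $\xi$ either non-null causal type that occurs in $\mathbb R^{r,s}$. The curvature on mixed planes generates $\mathfrak{so}(\xi^\perp)$.

For $\mathfrak{su}(1,m)$ with $m\ge2$, take the timelike cone over the Lorentzian Sasaki–Einstein circle bundle over the Kähler–Einstein product $\mathbb CH^1\times\mathbb CH^{m-1}$. It is Ricci-flat and Kähler. The curvature on mixed planes generates $\mathfrak{su}(m)$.

In both cases the identity $(\nabla_YR)(a,b)\xi=-R(a,b)Y$ shows that the holonomy algebra also contains the standard module of this subalgebra. It is therefore the full algebra; compare [ACL, §2].

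**Full affine holonomy.** Let $\mathfrak k\subset\mathfrak{so}(U)$ be a definite or Lorentzian member of $\mathcal R$. Consider a simply connected Ricci-flat manifold with holonomy $\mathfrak k$. Its affine holonomy algebra is either $\mathfrak k\ltimes U$ or conjugate to $\mathfrak k$. The second case occurs exactly when there is an Euler field.

The first case is realised analytically for every such $\mathfrak k$. For $\mathfrak{so}(U)$ use a Riemannian or Lorentzian Schwarzschild–Tangherlini metric, whose curvature operator is invertible. For the other algebras use compact simply connected examples [J]. These have no Euler field, by the divergence theorem.

**Type (II).** For a Ricci-flat metric, (1) shows that $J$ is parallel and that the conformal holonomy is the affine holonomy. Affine holonomy is additive under products. Take the product of flat $U_0$, metrics with full affine holonomy for $i\le j$, and cones for $i>j$. This realises type (II).

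### 6.2. Null hypersurfaces in Ricci-flat cones

**Lemma 6.** *Let $\widetilde M$ be analytic and Ricci-flat, of dimension $n+2$, with an Euler field $\xi$. Work near a point where $\xi$ is null and nonzero, and let $\Sigma=\{\langle\xi,\xi\rangle=0\}$. Assume one of the following:*

(i) *some analytic vector field in the kernel of the curvature is transverse to $\Sigma$;*

(ii) *$\widetilde M$ is pseudo-hyperkähler.*

*Then the holonomy algebra of $\widetilde M$ is a conformal holonomy algebra.*

*Proof.* Let $M\subset\Sigma$ be a hypersurface transverse to $\xi$. By the recognition theorem, $T\widetilde M|_M$ with $X=\xi$ is the normal tractor bundle of $M$. Since $R(\xi,\cdot)=0$, its holonomy algebra $\mathfrak h$ is also that of $T\widetilde M|_\Sigma$.

We claim that there are an analytic defining function $t$ for $\Sigma$ and an analytic vector field $Y$ with $dt(Y)=1$, such that each $R(Y,Z)$ is a linear combination of the values of $R$ on $\ker dt$, with analytic coefficients.

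In case (i) this is clear. In case (ii), let $I_1,I_2,I_3$ be the complex structures and choose $Y$ with $dt(I_aY)=0$ for all $a$. The curvature two-form is invariant under each $I_a$. Hence $R(Y,Z)=R(I_1Y,I_1Z)$ for $Z$ in the maximal quaternionic subspace of $\ker dt$. Also $R(Y,I_1Y)=-R(I_2Y,I_3Y)$, and cyclically. This proves the claim.

Choose an analytic frame along $\Sigma$ in which the connection form is $\mathfrak h$-valued, and extend it by parallel transport along $Y$. The connection form becomes a family $\omega_t$ of one-forms on $\Sigma$. By the claim,
$$
\partial_t\omega_t=\Lambda_t(d\omega_t+\omega_t\wedge\omega_t),
$$
where $\Lambda_t$ acts only on the form indices. By induction, all $t$-derivatives of $\omega_t$ at $t=0$ are $\mathfrak h$-valued. By analyticity, so is $\omega_t$. ∎

**Type (I) with at least two summands.** Take the product of flat $V_0$ and the cones of §6.1. We can choose their Euler fields $\xi_i$ non-null and not all of the same causal type. By scaling the radial coordinates, we find a point where $\sum\langle\xi_i,\xi_i\rangle=0$. Each $\xi_i$ is in the kernel of the curvature and transverse to $\Sigma$. Lemma 6(i) applies.

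**The complex algebras.** As in [ACL, §2], complexify a Ricci-flat Riemannian cone $dr^2+r^2g_B$ with holonomy $\mathfrak{so}(m)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$, and take the real part. The result is Ricci-flat and has the complexified holonomy algebra. Its Euler field satisfies $\langle\xi,\xi\rangle=\operatorname{Re}r^2$. Near $r=e^{i\pi/4}$, the field $i\xi$ is transverse to $\Sigma$ and lies in the kernel of the curvature. Lemma 6(i) applies.

**The algebras $\mathfrak{sp}(r,s)$ with $r,s\ge1$.** Put $m=r+s$. For $x_1,\dots,x_m\in\mathbb R^3$ let $x_0=-\sum_j x_j$. For $c\in\mathbb R^{m+1}$ consider the generalised Gibbons–Hawking metric [PP, BD]
$$
\sum_{j,k}\Phi_{jk}\,dx_j\cdot dx_k+\sum_{j,k}(\Phi^{-1})_{jk}(dy_j+A_j)(dy_k+A_k),\qquad\Phi_{jk}=\frac{c_j\delta_{jk}}{|x_j|}+\frac{c_0}{|x_0|}.
$$
The $A_j$ are the associated local monopole potentials. We take them linear in $c$, invariant under dilations, and without radial component.

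The metric is pseudo-hyperkähler wherever $\Phi$ is invertible. The field $\xi=2\sum x_j\cdot\partial_{x_j}$ satisfies $\mathcal L_\xi g=2g$, and its dual form is $2\,d\sum_{\alpha=0}^m c_\alpha|x_\alpha|$. So $\xi$ is an Euler field, with $\langle\xi,\xi\rangle=4\sum c_\alpha|x_\alpha|$.

When all $c_\alpha=1$, the metric is locally the hyperkähler quotient of $\mathbb H^{m+1}$ by the diagonal circle. This is the nonflat cone over the compact 3-Sasakian manifold $SU(m+1)/S(U(m-1)\times U(1))$. It is irreducible by Gallot's theorem [Gal], so its holonomy is $\mathfrak{sp}(m)$.

Holonomy of full dimension is detected by a nonzero minor in the components of finitely many derivatives of the curvature. After multiplication by a power of $\det\Phi$, this minor is analytic in $(c,x)$ on the connected set where all $x_\alpha\ne0$. So the holonomy has full dimension for a dense set of $(c,x)$.

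Now take $c_0=0$, and let $r$ of the other $c_j$ equal $-1$ and $s$ equal $1$. Choose a small ball on which $\langle\xi,\xi\rangle$ changes sign. A suitable small perturbation of $c$ keeps this sign change and the signature, and has holonomy $\mathfrak{sp}(r,s)$. Lemma 6(ii) applies.

### 6.3. The remaining irreducible algebras

Let $\mathfrak h$ be $\mathfrak{so}(V)$, $\mathfrak{su}(r,s)$, $\mathfrak g_{2(2)}$ or $\mathfrak{spin}(3,4)$. Each is simple. Conformal structures with holonomy contained in $\mathfrak h$ arise, respectively, from

* arbitrary metrics;
* Levi-nondegenerate real hypersurfaces in $\mathbb C^{r+s-1}$ [CG2];
* generic rank-two distributions in dimension five [N, HS];
* generic rank-three distributions in dimension six [Br, HS].

In each case the conformal structure is flat exactly where the underlying structure is flat.

The defining conditions on these structures are open. Under the natural weighted dilations, any germ converges smoothly to the flat model. So we can rescale a nonflat germ and cut it off to the flat model. This gives a conformal structure on a ball $M_0$ that is flat on some open set and has holonomy $0\ne\mathfrak h_0\subset\mathfrak h$.

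A parallel frame over the flat region identifies a small ball in it with an open subset of $\mathcal Q$. Since $\mathfrak h$ is simple, there are elements $\gamma_1,\dots,\gamma_l$ of its connected group such that the subalgebras $\operatorname{Ad}(\gamma_j)\mathfrak h_0$ span $\mathfrak h$.

Take $l$ copies of $M_0$, and compose the flat chart of the $j$-th copy with $\gamma_j$. Remove a smaller ball from each flat ball. Join consecutive copies along the resulting boundaries by thin tubes around immersed arcs in $\mathcal Q$, with the pulled-back flat conformal structure. The parallel frames match across the tubes up to sign. The interior of the result is simply connected, and its holonomy algebra is generated by the $\operatorname{Ad}(\gamma_j)\mathfrak h_0$. It therefore equals $\mathfrak h$.

This completes the proof of Theorem A and the realisation of type (I).

## 7. Existence in type (III)

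Fix data $(\mathfrak a,\mathfrak k,T)$ as in (III). By Section 5, it suffices to construct a conformal structure with a parallel totally null plane and these invariants.

Let $F_0\subset E_0$ be the smallest subspace with $T_0\subset L\wedge F_0$. Split $E=F\oplus E_C\oplus G$ as follows:

* $F$ is the sum of $F_0$ and the $E_i$, $i\ge1$, with $T_i=L\wedge E_i$;
* $E_C$ is the sum of $E_0\cap F_0^\perp$ and the $E_i$, $i\ge1$, with $T_i=0$;
* $G$ is the sum of the remaining $E_i$.

Accordingly $\mathfrak k=\mathfrak k_F\oplus\mathfrak k_C\oplus\mathfrak k_G$ and $T=T_F\oplus T_G$. The space $T_F$ is ruled, and $d(T_F)=d(T)$. If $\mathfrak a\ne0$, invariance gives $T_F=L\wedge F$. We first realise the data without $G$.

### 7.1. Choices

Let $m=\dim F$. If $m>0$, fix a unit vector $e_1\in F$ and write $x_1=\langle e_1,x\rangle$ for $x\in F$.

Let $(C,g_C)$ be a product of a flat space and Ricci-flat Riemannian cones, with holonomy representation $\mathfrak k_C$ on $E_C$. Let $\xi$ be its Euler field. Put
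$$
f=\varepsilon\Bigl(x_1^3+\frac3m\,x_1|\xi|^2\Bigr),\qquad\psi=-\frac{3\varepsilon}{m}\,x_1,
$$
where $\varepsilon=1$ if $\mathfrak a\supset\mathfrak{sl}(L)$ and $\varepsilon=0$ otherwise. If $m=0$, set $f=\psi=0$.

Choose a polynomial curve $S(u)$ of trace-free symmetric endomorphisms of $F$, and distinct reals $u_1,\dots,u_l$ with $l\ge2$, as follows.

* **If $\mathfrak a=0$,** we require that $(q+up)\wedge S(u)F\subset T_F$ for all $u$, and that these spaces at the $u_j$ span $T_F$. If $d(T)=0$, then $F=0$. Otherwise $d(T)\ge2$. Orthogonalise a polynomial basis of $D_{q+up}(T_F)$ over $\mathbb R(u)$. Combine the corresponding rank-one orthogonal projections with nonzero constant coefficients of sum zero, and clear denominators. The image of the resulting $S(u)$ is $D_{q+up}(T_F)$ for almost all $u$. Since $T_F$ is ruled, suitable $u_j$ exist.
* **If $\mathfrak a\ne0$ and $m\ge2$,** we arrange by interpolation that the spaces $S(u_j)(e_1^\perp)$ span $F$.
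* **If $\mathfrak a\ne0$ and $m=1$,** then $S=0$.

Finally, choose a polynomial curve $P_u$ that vanishes at all the $u_j$. We require its values to span $\mathcal P_0(\mathfrak k_F)$ if $\mathfrak a\subset\mathfrak{sl}(L)$, and $\mathcal P(\mathfrak k_F)$ otherwise. By Theorem LG and conditions 2 and 3, the elements $P_u(e)$ span $\mathfrak k_F$. Moreover $\nu=\nu(P_u)$ vanishes identically if and only if $\mathfrak a\subset\mathfrak{sl}(L)$.

### 7.2. The metric

We adapt Galaev's construction of Lorentzian holonomy [G2]. On $M_1=\mathbb R^2\times F\times C$ put
$$
g=2\,du\,(dv+\alpha)+|dx|^2+g_C+(2\lambda v+H)\,du^2,\qquad\alpha=\tfrac23\langle P_u(x)x,dx\rangle,\qquad\lambda=\langle\nu,x\rangle .
$$
The function $H$ is independent of $v$ and is chosen below. Use the frame
$$
K=\partial_v,\qquad\hat e=\partial_e-\alpha(e)\partial_v\ \ (e\in F),\qquad N=\partial_u-(\lambda v+\tfrac12H)\partial_v,
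$$
together with a frame of $C$. We identify vectors and covectors on $F$.

The cyclic identity gives $d\alpha(\partial_e,\partial_{e'})=2\langle P_u(x)e,e'\rangle$. The first structure equation then shows that the Levi-Civita connection form is
$$
\omega=\omega_C+\bigl(P_u(x)+\lambda\,K\wedge N+K\wedge b\bigr)du-K\wedge P_u(x)dx,\qquad b=v\nu+\tfrac12\operatorname{grad}H-\partial_u\alpha-\lambda\alpha. \tag{6}
$$
Gradients, Hessians and Laplacians are taken on $F\times C$.

The curvature of (6) is that of $C$ plus a tensor of the form (3). In that tensor $R=0$, $w=0$ and $P=P_u$, and $S$ is replaced by $\frac12\operatorname{Hess}H+S_0$. Here $S_0$ vanishes on $TC$, and for $e\in F$,
$$
S_0e=(\partial_uP_u)(x)e+(P_u(x)+\lambda)P_u(x)e-\partial_e(\partial_u\alpha+\lambda\alpha)-\alpha(e)\nu .
$$
Hence $\operatorname{Ric}=-(\frac12\Delta H+\operatorname{tr}S_0)\,du^2$.

Let $x'$ be the component of $x$ orthogonal to $F_0$. Then $S_0$ is polynomial in $(u,x')$ and vanishes at $x'=0$. So there is a polynomial $H_*(u,x')=O(|x'|^3)$ with $\frac12\Delta H_*=-\operatorname{tr}S_0$. Set
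$$
H=H_*+\langle S(u)x,x\rangle+f .
$$
Since $\Delta f=-2(m+\dim C)\psi$, the Schouten tensor is $\rho=\psi\,du^2$. If $\dim M_1=2$, we use (1) with $\rho=0$ as the definition of a flat connection.

By (1) and (6),
$$
\nabla J=\psi\,du\otimes K,\qquad\nabla K=du\otimes(\lambda K-J). \tag{7}
$$
So $L=\operatorname{span}(J,K)$ is a parallel totally null plane. Let $(\mathfrak a',\mathfrak k',T')$ be the invariants of the holonomy.

### 7.3. Computation of the invariants

We compare fibres by parallel transport along the $u$-axis, where $x=0$, $v=0$ and the point of $C$ is fixed. There $\lambda=\psi=0$. So $p=-J$ and $q=K+uJ$ are parallel along the axis, and $K=q+up$. The classes of the $\hat e$ in $L^\perp/L$ are also parallel along it.

At $u=u_j$ on the axis, the tractor curvature satisfies
$$
\Omega(\hat e,N)=K\wedge\bigl(S(u_j)e+\tfrac12(\operatorname{Hess}f)e+d\psi(e)X\bigr),\qquad e\in F. \tag{8}
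$$

**The algebra $\mathfrak k'$.** The connection on $L^\perp/L$ is $\omega_C+P_u(x)du$. Its curvature is $R_C+P_u(dx)\wedge du$. Thus $\mathfrak k'=\mathfrak k_F\oplus\mathfrak k_C$.

**The algebra $\mathfrak a'$.** By (7), the curvature of $L$ has trace $d\lambda\wedge du$. So $\mathfrak a'\subset\mathfrak{sl}(L)$ if and only if $\mathfrak a\subset\mathfrak{sl}(L)$.

If $\varepsilon=0$, then $p$ is parallel. The bundle $L$ is flat if $\nu\equiv0$, and otherwise $\mathfrak a'=\mathfrak a_p$ by Step 1. If $\varepsilon=1$, then (8) with $e=e_1$ and $j=1,2$ gives nonzero nilpotent endomorphisms of $L$ with different images. So $\mathfrak a'\supset\mathfrak{sl}(L)$. In every case $\mathfrak a'=\mathfrak a$.

**The inclusion $T'\subset T_F$.** For a vector field $Y$ on $C$ we have $\langle b,Y\rangle=\frac12Yf=-\psi\langle Y,\xi\rangle$. Using (1), (6) and (7), we get
$$
\nabla\bigl(Y+\langle Y,\xi\rangle J\bigr)=\nabla^CY+\langle\nabla^CY,\xi\rangle J .
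$$
So $TC$ lifts to a parallel nondegenerate subbundle of $L^\perp$. Hence $T'\subset L\wedge F$. This proves the inclusion when $\mathfrak a\ne0$.

If $\mathfrak a=0$, then $p$ and $q$ are parallel everywhere. For $e\in F_0$ we find
$$
\nabla\bigl(\hat e+\langle e,x\rangle J\bigr)=\langle S(u)x,e\rangle\,du\otimes(q+up).
$$
These sections, together with $p$ and $q$, span a parallel subbundle. Its connection form takes values in the abelian algebra $T_0\subset\operatorname{Hom}(F_0,L)$. So the $L\wedge F_0$-component of $T'$ lies in $T_0$, and again $T'\subset T_F$.

**The inclusion $T_F\subset T'$.** If $\mathfrak a=0$, this follows from (8) and the choice of $S$.

If $\mathfrak a\ne0$ and $m\ge2$, then (8) gives $(q+u_jp)\wedge S(u_j)e\in T'$ for all $e\perp e_1$. Invariance under $\mathfrak a$ then gives $T'=L\wedge F$.

If $\mathfrak a\ne0$ and $m=1$, then $d(T')>0$ by (5). So again $T'=L\wedge F$.

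This realises the data when $G=0$.

### 7.4. Adding the factor $G$

Suppose $G\ne0$. For each $E_i\subset G$, the space $T_i$ is a proper nonzero submodule of $E_i\oplus E_i$, so it is isomorphic to $E_i$. Therefore $T_G=\iota(G)$ for an injective map
$$
\iota(e)=p\wedge C_1e+q\wedge C_2e,
$$
where $C_1,C_2$ commute with $\mathfrak k_G$. Invariance under $\mathfrak a$ forces either $\mathfrak a=0$, or $\mathfrak a=\mathfrak a_p$ and $C_2=0$. In both cases, the vectors of $L$ that occur in $\iota$ are parallel tractors on $M_1$.

By §6.1 there is a contractible analytic Ricci-flat Riemannian product $B$ with affine holonomy $\mathfrak k_G\ltimes G$. Let $\theta$ be an adapted $G$-valued coframe, and let $\omega_B$ be its $\mathfrak k_G$-valued connection form.

We have $\frac12[\iota\theta\wedge\iota\theta]=\eta\,z$ for a two-form $\eta$. This form is $\mathfrak k_G$-invariant, hence parallel and closed. Choose $\beta$ with $d\beta=-\eta$, taking $\beta=0$ if $\eta=0$. In particular $\beta=0$ if $\mathfrak a=\mathfrak a_p$.

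Let $\mathcal T_1$ be the tractor bundle of $M_1$, with connection $\nabla^1$ and curvature $\Omega_1$. On $\mathcal T_1\oplus G$ over $M_1\times B$ define
$$
\nabla=(\nabla^1\oplus d)+\mathcal A,\qquad\mathcal A=\omega_B+\iota\theta+\beta z .
$$
Since $\omega_B$ is torsion-free, the curvature is $\Omega_1+R_B$. It annihilates the section $X$ of $\mathcal T_1$. Moreover
$$
\nabla X=\nabla^1X+\beta K+\Gamma\theta,\qquad\Gamma=C_1-uC_2 .
$$
On each $E_i\subset G$, the map $\Gamma$ lies in the commutant of $\mathfrak k_i$. So, except for at most one value of $u$, it is a nonzero multiple of an isometry commuting with $\mathfrak k_i$. Restrict $u$ to an interval without exceptional values. Then $\nabla X$ is an isomorphism onto $X^\perp/\mathbb RX$.

We check the Ricci contraction. By pair symmetry, $R_B(\Gamma^{-1}\cdot,\Gamma^{-1}\cdot)$ is a multiple of $R_B$ on each $E_i$, so it is Ricci-flat. The term $\beta K$ occurs only when $\mathfrak a=0$. In that case $\Omega_1(K,\cdot)=0$ by (3), so this term does not affect the contraction of $\Omega_1$. By the recognition theorem, $\nabla$ is the normal tractor connection of a Lorentzian conformal structure.

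In a holonomy frame for $M_1$, the connection form of $\nabla^1$ commutes with $\mathcal A$, and the two forms depend on separate variables. So the holonomy algebra of $\nabla$ is the sum of their holonomy algebras. By analyticity, restricting $u$ has not changed that of $\nabla^1$. Modulo $z$, the form $\mathcal A$ is the affine connection of $B$, with holonomy $\mathfrak k_G\ltimes\iota(G)$.

The invariants of $\nabla$ are therefore $(\mathfrak a,\mathfrak k,T)$. This completes the proof of Theorem B. ∎

## 8. Proofs of the corollaries

**Corollary C.** For $n=3$, types (I) and (II) give $0$ and $\mathfrak{so}(2,3)$. In type (III) we have $\dim E=1$, and conditions 3 and 4 leave only $0$ and $\mathfrak{sl}(L)\ltimes\mathfrak{heis}_3$.

For $n=4$, types (I) and (II) give the first six algebras. In type (III) we have $\dim E=2$. If $\mathfrak k=0$, then $\mathfrak a\subset\mathfrak{sl}(L)$, and the nonzero possibilities are the next three. If $\mathfrak k=\mathfrak{so}(2)$, then $T=L\wedge E$ and $\mathfrak a\not\subset\mathfrak{sl}(L)$. This gives the last two.

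For $n\ge6$, fix a four-dimensional subspace $F\subset E$. For any basis $e_1,\dots,e_4$ of $F$, not necessarily orthonormal, put
$$
T=\operatorname{span}\{(q+tp)\wedge(e_1+te_2),\ (q+tp)\wedge(e_3+te_4):t\in\mathbb R\}.
$$
This space is ruled and has $d(T)=2$. So $T\oplus\mathbb Rz$ is a conformal holonomy algebra.

The stabiliser of $T$ in $GL(F)$ consists of the maps preserving all the planes $\operatorname{span}(e_1+te_2,e_3+te_4)$. It is isomorphic to $GL(2,\mathbb R)$. So these spaces $T$ form a manifold of dimension $12$.

A conjugacy between two of the algebras preserves $L$, the image of $z$, and it preserves $L\oplus F$, the span of the images of all elements. It therefore acts on $T$ through $GL(L)\times O(F)$. Scalars act trivially on subspaces, so the orbits have dimension at most $9$. Hence there are uncountably many. ∎

**Corollary D.** The algebra $\mathfrak{so}(m,\mathbb C)$ is the isotropy algebra of $SO(m+1,\mathbb C)/SO(m,\mathbb C)$. For every member of $\mathcal C$ other than $\mathfrak{so}(V)$ and $\mathfrak{so}(m,\mathbb C)$, all algebraic curvature tensors are Ricci-flat. A nonflat symmetric space with irreducible isotropy is never Ricci-flat; see [ADL]. The claim now follows from Theorem A. ∎
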